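# The exact tangent to the critical curve of site-bond percolation on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical curve of site-bond percolation on $\mathbb Z^2$ leaves the pure bond point with the slope $\frac83-\frac{7\sqrt3}{\pi}+\frac{18}{\pi^2}$. This number is transcendental, so the curve satisfies no polynomial equation with algebraic coefficients. The proof expresses the slope through first variations of the leading eigenvalue of the six-vertex transfer matrix at $\Delta=-1/2$, and finds them from functional relations in the spectral parameter.

## 1. Introduction

Site-bond percolation, in which both the vertices and the edges of a lattice are removed at random, goes back to Frisch and Hammersley [1]. On the square lattice its critical curve joins the bond threshold $1/2$ to the site threshold $0.5927\ldots$. The bond endpoint is the only point of the curve that is known exactly. The other rigorous results are inequalities and qualitative properties [2, 3]. Approximate formulas were proposed in [4, 5], and finding the true law is stated as an open problem in [5].

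This problem is a case of a wider one. The planar critical surfaces found so far come from duality and the star-triangle relation, and they are zero sets of polynomials with integer coefficients. Scullard and Ziff attached such a polynomial to unsolved lattices as well [6]. It depends on a finite basis, and larger bases give very accurate thresholds [7]. It is natural to ask whether an unsolved planar model might have an algebraic critical surface too, or whether one can prove that it has none. Scullard [8] argued that for many lattices no finite basis is exact, and related this to the algebraicity of thresholds. The survey [9] asks for a proof that some thresholds have no closed form.

In the present paper we answer the question about critical surfaces for site-bond percolation on $\mathbb Z^2$. We compute the tangent to its critical curve at the bond endpoint and find that the slope is transcendental. To our knowledge this is the first planar periodic percolation model whose critical surface is proved not to be algebraic over $\overline{\mathbb Q}$. We determine neither the rest of the curve nor the arithmetic nature of any single threshold.

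Removing sites destroys the star-triangle relation. To first order, however, its effect is a ratio of two pivotal probabilities at the solvable point. The existence of this ratio follows from Kesten's separation of arms [10, 11], in the manner of Garban, Pete and Schramm [12]. To evaluate it we use the two transfer matrix sectors of Jacobsen's eigenvalue method [7] and compare their responses to a local defect. The difference satisfies a reduced quantum Knizhnik–Zamolodchikov (qKZ) equation up to a small error. Such equations are due to Jimbo and Miwa [13], and a finite-size form was given by Aufgebauer and Klümper [14]. Our explicit solution is an integral of the type found in [13], written in a loop basis as by Di Francesco and Zinn-Justin [15]. The main work is to prove that percolation selects this particular solution.

Section 2 defines the model, states the results and reduces them to the calculation of pivotal amplitudes. Section 3 introduces the observable on the cylinder and derives its functional relations and bounds. Section 4 solves these relations, proves convergence to the solution and evaluates the integrals. Section 5 lists what remains open.

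## 2. Site-bond percolation, problem statement and main result

### 2.1. Definition of the model

Each site of $\mathbb Z^2$ is present with probability $s$ and each bond is occupied with probability $p$, all independently. A bond is *open* if it is occupied and both its ends are present. Otherwise its dual bond is open. Let $p_c(s)$ be the infimum of those $p$ for which there is an infinite open cluster. Thus $p_c(1)=1/2$.

We use the FKG and Reimer inequalities and the following standard facts.

* At $s=1$, $p=1/2$ the RSW estimates, separation and quasi-multiplicativity of arms hold. The half-plane three-arm and the plane five-arm probabilities between scales $r$ and $R$ are $O((r/R)^2)$ [10, 11].
* The transition is sharp. Open connections decay exponentially for $p<p_c(s)$ and dual ones for $p>p_c(s)$ [16, 17, 18]. These results apply because the model is two-parameter site percolation on the subdivided square lattice.

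The letters $c,C$ denote positive constants.

We work in the loop representation. Every bond is a diagonal of a square tile, and the tile carries two arcs that avoid its open primal or dual diagonal. Let $B_R$ be the block of $2R\times2R$ tiles centred at a site $v$. The block $B_1$ consists of the four bonds at $v$. Its corners are the neighbours $v_1,\dots,v_4$ of $v$, and its boundary carries eight arc ends.

A *filling* of a disc with $2k$ ends is a non-crossing pairing of the ends inside the disc. Let $\mathcal L_k$ be the span of the fillings, and $\mathcal L_k^0$ the subspace of combinations whose coefficients sum to zero. The 14 fillings of $B_1$ are the non-crossing partitions of $\{v_1,\dots,v_4\}$. We write $\varnothing$ for the partition into singletons and "all" for the partition with one block.

Two elements of $\mathcal L_4^0$ matter most.

* $X_v$ is the average filling made by four bonds of probability $1/2$, minus $\varnothing$.
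* $X_e$, for a bond $e$ at $v$, is the average filling with $e$ open minus that with $e$ closed.

An *exterior* $\alpha$ of $B_R$ is a non-crossing pairing, drawn outside $B_R$, of all its ends but four. These four *defects* run to infinity and bound two primal and two dual sectors. Put critical bond percolation in $B_R\setminus B_1$ and a filling $X$ in $B_1$. Let $\Phi_\alpha(X)$ be the probability that the two primal sectors are joined, extended linearly in $X$. Then $\Phi_\alpha(X_v)$ and $\Phi_\alpha(X_e)$ are the probabilities that $v$ and $e$ are pivotal.

### 2.2. The critical curve and the pivotal amplitudes

Our main result is the following.

**Theorem 1.** *As $s\uparrow1$,*
$$p_c(s)=\frac12+\kappa\,(1-s)+o(1-s),\qquad \kappa=\frac83-\frac{7\sqrt3}{\pi}+\frac{18}{\pi^2}=0.63114\ldots$$

The simulations of [5] give $p_c(0.95)=0.5334(3)$ and $p_c(0.90)=0.5716(3)$. The corresponding difference quotients extrapolate linearly to $0.62(1)$.

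**Corollary.** *No nonzero polynomial $P(s,p)$ with algebraic coefficients vanishes on the critical curve near $s=1$. In particular, no critical polynomial of a finite basis is exact for this model.*

Indeed, let $P_m(x,y)$ be the lowest nonzero homogeneous part of $P(1-x,\frac12+y)$. If $P$ vanished on the curve, Theorem 1 would give $P_m(1,\kappa)=0$. Then $\kappa$, and hence $\pi$, would be algebraic.

Theorem 1 is a consequence of a statement about critical bond percolation.

**Theorem 2.** *For $X\in\mathcal L_4^0$ the ratio $\Phi_\alpha(X)/\Phi_\alpha(X_e)$ has a limit $\Phi(X)$ as $R\to\infty$, uniformly over the exteriors $\alpha$ of $B_R$. Denote by $A_{\rm adj},A_{\rm opp},A_{\rm two},A_{\rm tri},A_{\rm all}$ the values of $\Phi(P-\varnothing)$ when the partition $P$ joins, respectively, two adjacent corners, two opposite corners, two adjacent pairs, three corners and all corners. Then*
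$$A_{\rm adj}=\frac{52}3-\frac{56\sqrt3}{\pi}+\frac{144}{\pi^2},\qquad A_{\rm opp}=\frac{56}3-\frac{64\sqrt3}{\pi}+\frac{180}{\pi^2},\tag{1}$$
$$A_{\rm two}=4-2A_{\rm adj},\qquad A_{\rm tri}=4-A_{\rm opp},\qquad A_{\rm all}=2A_{\rm opp}.\tag{2}$$

In particular,
$$\Phi(X_v)=\tfrac1{16}\left(4A_{\rm adj}+2A_{\rm opp}+4A_{\rm tri}+A_{\rm all}\right)=1+\tfrac14A_{\rm adj}=2\kappa .$$

*Proof of Theorem 1 from Theorem 2.* Fix $\kappa'\ne\kappa$. Let $e,e'$ be the bonds leaving $v$ in the two positive coordinate directions. Choose $R$ so that, for every exterior $\alpha$ of $B_R$, the number
$$\kappa'\left(\Phi_\alpha(X_e)+\Phi_\alpha(X_{e'})\right)-\Phi_\alpha(X_v)\tag{3}$$
is nonzero and has the sign of $\kappa'-\kappa$.

In an $n\times n$ square, call a site *inner* if its block $B_R$ lies in the interior. Delete each inner site with probability $t$, and occupy its bonds $e,e'$ with probability $\frac12+\kappa't$. Keep all other variables critical. Let $f_n(t)$ be the probability of a left-right crossing.

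By Russo's formula, $f_n'(t)$ is a sum over the inner sites. In the term of $v$, condition on which bonds outside $B_R$ are open, and follow the four interfaces that start at the corners of the square. Either two of them join and the crossing event is decided, or they define an exterior $\alpha$. The conditional law of the variables in $B_R$ is within $O_R(t)$ of the critical one, so the conditional contribution is (3) plus $O_R(t)$. There are finitely many $\alpha$. Hence $(\kappa'-\kappa)f_n'(t)\ge0$ for $t\le t_0$, with $t_0$ independent of $n$.

Let $\kappa'>\kappa$ and $t\le t_0$. Then $f_n(t)\ge f_n(0)\ge c$. Suppose that $\frac12+\kappa't<p_c(1-t)$. Take about $n/\log^2n$ disjoint corridors joining the bottom of the square to its top. Give them width $K\log(2+h)$ at distance $h$ from the nearer of these two sides.

Outside a layer of bounded width the model is homogeneous and subcritical. So, for large $K$, a site on the left side of a corridor is joined to its right side with probability at most $\min(1-c,Ch^{-2})$. By FKG each corridor is uncrossed with probability bounded below, and the corridors are independent. This gives $f_n(t)\to0$, a contradiction.

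Thus $p_c(1-t)\le\frac12+\kappa't$. For $\kappa'<\kappa$, the same argument with dual crossings gives the opposite inequality. ∎

### 2.3. Existence of the amplitudes

Let $w(\alpha)$ be the probability that all four defects reach $B_1$. Note that $w(\alpha)=\Phi_\alpha(\mathrm{all}-\varnothing)$. The next lemma is a version of the coupling property of [12] that is uniform in the exterior.

**Lemma 1.** *For $X\in\mathcal L_4^0$, the ratio $\Phi_\alpha(X)/w(\alpha)$ has a limit $\Phi^*(X)$ as $R\to\infty$, uniformly in $\alpha$.*

*Proof.* Take $X$ real and call the ratio $q(\alpha)$. It is bounded. Let $\hat{\mathbb P}_\alpha$ be the law conditioned on the defects reaching $B_1$. Under this law, the configuration outside $B_r$ induces an exterior $\beta$ of $B_r$, and $q(\alpha)=\hat{\mathbb E}_\alpha q(\beta)$. Hence $M_R=\max_\alpha q$ decreases with $R$ and $m_R=\min_\alpha q$ increases. We show that $M_R-m_R\to0$.

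*A good scale.* We have $w(\alpha)\ge R^{-C}$ for every $\alpha$. Indeed, the four sectors can be joined to $B_1$ by arms of their own colours, in disjoint corridors that each consist of $O(\log R)$ RSW rectangles.

Call $r$ *good* if the interfaces crossing $B_{2r}\setminus B_r$ end on $\partial B_r$ at mutual distances at least $\eta r$. By the half-plane three-arm bound, a large $r$ is bad with probability at most $\delta$ when $\eta=\eta(\delta)$ is small.

Consider the $\ell\ge c\log R$ dyadic scales in $[\sqrt R,R/2]$. More than $\ell/8$ of them are bad with probability at most $2^\ell\delta^{\ell/8}$. For small $\delta$ this is at most $R^{-C}/8$. So the expected number of bad scales under any $\hat{\mathbb P}_\alpha$ is at most $\ell/4$. Consequently, for the two exteriors attaining $M_R$ and $m_R$, there is a common scale $r\ge\sqrt R$ that is good with conditional probability at least $1/2$ for each.

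*A common component.* Let $\pi_4(r)$ be the probability of four alternating arms from $B_1$ to $\partial B_r$. Let $E$ be the event that

* four well-separated alternating arms join $B_{\varepsilon r}$ to fixed landing areas on $\partial B_{r/2}$, and
* exactly four interfaces cross $B_{r/4}\setminus B_{\varepsilon r}$.

On $E$, the configuration in this last annulus determines an exterior $\beta$ of $B_{\varepsilon r}$.

Separated arms from $B_1$ to the landing areas have probability at least $c\pi_4(r)$. By quasi-multiplicativity and Reimer's inequality, the part of that event with six interfaces across the annulus has probability at most $C\varepsilon^c\pi_4(r)$. So we can fix $\varepsilon$ with $\mathbb E[1_E\,w(\beta)]\ge c\pi_4(r)$. Let $\nu$ be the law of $\beta$ under the normalized weight $1_E\,w(\beta)$.

Now explore the four defect lines of $\alpha$ until they first reach $B_r$, and suppose that their tips are $\eta r$ apart. Apply RSW and the FKG inequality for locally monotone events [10, 11], conditionally on the configuration in $B_{r/4}$. At the cost of a factor $c(\eta)$, the four arms in $E$ extend to the sides of matching colour of the four explored lines. The exterior induced on $B_{\varepsilon r}$ is then $\beta$. The defects reach $B_1$ with conditional probability at most $\pi_4(r)$. Therefore, under $\hat{\mathbb P}_\alpha$ and given such an exploration, the law of the exterior of $B_{\varepsilon r}$ dominates $c\nu$.

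Applying this to the two extremal exteriors gives
$$M_R-m_R\le(1-c/2)(M_{\varepsilon r}-m_{\varepsilon r}).$$
Letting $R\to\infty$ finishes the proof. ∎

## 3. Percolation on a cylinder and the six-vertex model

### 3.1. The observable

Put
$$[u]=\sin(u/3),\qquad d(u)=[\pi+u][\pi-u],$$
so that $\sin u=4[u]d(u)$. Number the ends of a disc counterclockwise, and call the interval between the ends $i$ and $i+1$ the *gap* $i$. The Temperley–Lieb generators $e_i$ act on fillings with loop weight 1. The rotation $\rho$ renumbers the ends by $i\mapsto i+1$. Define
$$\check R_i(u)=\frac{[\pi-u]+[u]\,e_i}{[\pi+u]} .$$
These operators preserve $\mathcal L_k^0$. They satisfy the Yang–Baxter equation and $\check R_i(u)\check R_i(-u)=1$. A quarter turn of the diagram takes $\check R(u)$ to $\check R(\pi-u)$.

Consider a vertical cylinder of even circumference $L$. In a row with parameter $\lambda$, a tile joins west to south and north to east with weight $[\pi-\lambda]/[\pi+\lambda]$. The other tile has weight $[\lambda]/[\pi+\lambda]$. Contractible loops have weight 1, and **non-contractible loops have weight 0**.

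The commuting transfer matrices $T(\lambda)$ act on the link patterns of a punctured disc. Here $T(\pi/2)$ is critical percolation and $T(0)$ is the shift. The space splits as $W_0\oplus W_1$ according to the parity of the gaps that see the puncture, and $T(\lambda)$ exchanges the two summands [7].

The matrix $T(\pi/2)^2$ is primitive on each summand. Let $u_0$ and $u_1=T(0)u_0$ be its Perron vectors, and $u_0^*,u_1^*$ the dual left eigenvectors. Indices are taken modulo 2. By commutativity, $T(\lambda)u_j=\Lambda(\lambda)u_{j+1}$ for a scalar function $\Lambda$ with $\Lambda(0)=1$.

Cut $k$ consecutive rows along a vertical slit. Their parameters are $\lambda=(\lambda_1,\dots,\lambda_k)$, from bottom to top. The slit has the ends $1,\dots,k$ on its right side and $k+1,\dots,2k$ on its left side. We assign to them the angles
$$\theta(\lambda)=(\lambda_1,\dots,\lambda_k,\ \lambda_k+\pi,\dots,\lambda_1+\pi).\tag{4}$$
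The space $\mathcal L_k$ becomes the Temperley–Lieb algebra, whose unit restores the rows. Let $T_X$ be the $k$-row operator with $X$ inserted in the slit. Our observable is
$$F_L(\lambda)(X)=\frac{u_k^*(T_Xu_0)-u_{k+1}^*(T_Xu_1)}{\Lambda(\lambda_1)\cdots\Lambda(\lambda_k)} .$$
It is the difference between the first variations of the leading eigenvalue in the two sectors.

An uncut row added on top leaves $F_L$ unchanged, and one added at the bottom changes its sign. If $s_j$ exchanges $\lambda_j$ and $\lambda_{j+1}$, the Yang–Baxter equation gives
$$F_L(s_j\lambda)(X)=F_L(\lambda)\big(\check R_j(u)\check R_{2k-j}(-u)X\big),\qquad u=\lambda_{j+1}-\lambda_j .\tag{5}$$
In the algebra, the argument on the right is $\check R_j(u)X\check R_j(u)^{-1}$.

**Lemma 2.** *There is a constant $\gamma_L$ such that*
$$F_L(\lambda)(e_j-1)=(-1)^{j-1}\gamma_L\,d(\lambda_{j+1}-\lambda_j),\qquad 1\le j<k.\tag{6}$$

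*Proof.* Removing the uncut rows reduces the claim to $k=2$. The function $f_{12}=F_L(\lambda_1,\lambda_2)(e_1-1)/d(\lambda_2-\lambda_1)$ is symmetric by (5). With $\lambda_{ij}=\lambda_i-\lambda_j$, take the logarithmic derivative in $\lambda_1$ of
$$\check R_1(\lambda_{21})\check R_2(\lambda_{31})\check R_1(\lambda_{32})=\check R_2(\lambda_{32})\check R_1(\lambda_{31})\check R_2(\lambda_{21}).$$
Here $\check R_j'\check R_j^{-1}$ is a constant times $(e_j-1)/d$. Applying $F_L(\lambda_1,\lambda_2,\lambda_3)$ and using (5) gives $f_{12}-f_{13}=f_{13}-f_{12}$. So $f$ is constant. ∎

To interpret $F_L$, take a long cylinder of critical percolation with both ends wired. Let $Z(X)$ be the probability that the ends are connected when a block $B_1$ in the middle is filled with $X$, divided by the unconditioned probability, in the limit of infinite length. Define $Z^*(X)$ in the same way for the dual lattice, and put $H_L=Z-Z^*$.

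The ends are connected exactly when no non-contractible loop separates them. A cut row with parameter 0 turns its two ends into the ends of a cut vertical line. Hence, for a suitable labelling of $W_0,W_1$,
$$F_L(0,0,\tfrac\pi2,\tfrac\pi2)(X)=H_L(\mathcal BX),\qquad \mathcal B=\check R_6\check R_5\check R_7\check R_6,\tag{7}$$
with all four factors taken at $\pi/2$. The invertible operator $\mathcal B$ is the block of four tiles where the two cut vertical lines cross the two upper rows.

**Lemma 3.**

*(i) $e^{-C/L}\le\Lambda(\pi/2)\le e^{-c/L}$.*

*(ii) $H_L(X_e)=|\gamma_L|\ge cL^{-2}$.*

*(iii) For fixed $R$ there are weights $m_\alpha\ge0$ on the exteriors of $B_R$ such that $H_L=\sum_\alpha m_\alpha\Phi_\alpha+O_R(L^{-2-c})$ on $\mathcal L_4^0$.*

*Proof.* (i) is the RSW estimate for the connection probability $P$ of a long cylinder.

(ii) The analogue of (7) for a single tile involves $F_L(0,\pi/2)$ and one factor $\check R(\pi/2)$, which multiplies $e_1-1$ by $1/2$. Since $d(\pi/2)=1/2$, formula (6) gives $H_L(X_e)=|\gamma_L|$.

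This number is the sum of the pivotal probabilities of a bond and of its dual bond, each divided by $P$. It therefore equals twice the limiting value, per bond, of $\partial_p\log P$ at $p=1/2$. Every increasing event satisfies $\partial_p\log P\ge|\log P|/(p|\log p|)$ [18, Theorem 2.38]. Now use (i).

(iii) Condition on the configuration outside $B_R$, in either of the two models. If it contains a non-contractible loop, the event is decided. Otherwise, consider the outside arcs that, together with $B_R$, separate the two ends of the cylinder. Their number is even.

* If there are none, the event is decided.
* If there are two, cutting them gives an exterior $\alpha$. It contributes a nonnegative multiple of $\Phi_\alpha$ to $Z$, or of $-\Phi_\alpha$ to $Z^*$.
* If there are four or more, eight alternating arms cross $B_{L/8}\setminus B_R$. By the five-arm bound and Reimer's inequality this has probability $O_R(L^{-2-c})$.

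The last case contributes only if the ends are connected when $B_{L/8}$ is fully open. That event is independent of the arms. Its probability is at most $CP$, by FKG with a circuit around $B_{L/8}$. ∎

### 3.2. Bounds in the spectral parameter

Put $Y=0.9\log L$ and
$$\Omega=\{-1/L\le\operatorname{Re}z\le\pi,\ |\operatorname{Im}z|\le Y\}.$$
Let $\lambda^{(j)}$ denote $\lambda$ with $\lambda_j$ replaced by $\lambda_j+\pi$. For $k=4$ and $\theta=\theta(\lambda)$, define
$$M_1(\lambda)=\check R_7(\theta_8-\theta_7)\check R_6(\theta_8-\theta_6)\cdots\check R_2(\theta_8-\theta_2)\,\rho .$$

**Lemma 4.** *Let $L$ be large and $k=4$.*

*(i) $|\Lambda|\ge c$ on $\Omega$.*

*(ii) $\|F_L(\lambda)\|\le C\exp\left(\frac13\sum_j|\operatorname{Im}\lambda_j|\right)$ for $\lambda\in\Omega^4$.*

*(iii) If $\lambda_1\in\Omega$, $\operatorname{Re}\lambda_1=-1/L$, $\lambda_2=0$ and $|\lambda_{3,4}-\pi/2|\le1/10$, then*
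$$\|F_L(\lambda^{(1)})+F_L(\lambda)M_1(\lambda)\|\le\exp(-L^c).\tag{8}$$

*Proof.* **The vertex model.** Orient the loops [19]. Give the weight $e^{\pm i\pi/12}$ to each quarter turn, and $\pm i$ to each crossing of the vertical line through the slit. This maps $W_0\oplus W_1$ to the sector $S^z=0$ of a twisted six-vertex model. The map is an isomorphism provided the weight of non-contractible loops differs from $\pm2\cos(j\pi/3)$ for $1\le j\le L/2$ [20, 21]. The weight 0 satisfies this condition.

After a diagonal gauge transformation on the horizontal line, the matrix $R(z)$ of a vertex has the symmetric weights
$$(a,b,c)=\big([\pi-z],\,[z],\,[\pi]\big)/[\pi+z].$$
The gauge multiplies the off-diagonal entries of the monodromy matrix by $e^{\pm i(\pi/6-z/3)}$. We also have $T(z)^\dagger=T(\pi-\bar z)$.

The matrix $R(z)$ is unitary for $\operatorname{Re}z=0$, and its partial transpose is unitary for $\operatorname{Re}z=\pi$. By the Phragmén–Lindelöf principle, the monodromy entries have norm at most 1 in the strip between these lines. In particular $|\Lambda|\le2$ there. For $-1/L\le\operatorname{Re}z\le0$ their norms are at most $(1+C/L)^L$. Restoring the gauge factors, we get
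$$\|T_X\|\le C\|X\|\exp\Big(\tfrac13\sum_j|\operatorname{Im}\lambda_j|\Big).$$

The vectors $u_0\pm u_1$ belong to simple eigenvalues of the Hermitian operator $T(\pi/2)$. So their spectral projections $P_\pm$ have norm 1. The square of the numerator of $F_L$ equals $\pm4\operatorname{Tr}(P_+T_XP_-T_X)$. The numerator is therefore at most $2\|T_X\|$, and (ii) will follow from (i).

**Fusion.** Take a row $z$ with a row $z+\pi$ above it. An arc that joins the two rows on the left passes through each column with weight 1. In the vertex model, $R_a(z)R_b(z+\pi)$ acts as the identity on $({\uparrow\downarrow}+{\downarrow\uparrow})\otimes\mathbb C^2$.

On the quotient, with the basis $\uparrow\uparrow,\ \uparrow\downarrow,\ \downarrow\downarrow$ of the horizontal space, direct multiplication gives $[z]/d(z)$ times a block matrix. It has two blocks $-[\pi-z]$ and two blocks
$$\begin{pmatrix}[\pi+z]&\pm[\pi]\\ \mp[\pi]&-[z]\end{pmatrix}.$$
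This quotient operator is unitary for $\operatorname{Re}z=-\pi/2$, and its partial transpose is unitary for $\operatorname{Re}z=\pi/2$.

So the entries of the quotient monodromy have norm at most 1 for $|\operatorname{Re}z|\le\pi/2$. They vanish to order $L$ at $z=0$. By the Schwarz lemma their norms are at most
$$|\tan(z/2)|^L\le\exp\big(-cLe^{-|\operatorname{Im}z|}\big),\qquad|\operatorname{Re}z|\le\pi/4 .\tag{9}$$
Taking the trace, we obtain
$$\Lambda(z)\Lambda(z+\pi)=1+O(e^{-L^c}),\qquad |\operatorname{Re}z|\le\pi/4,\quad|\operatorname{Im}z|\le0.99\log L.\tag{10}$$

**Proof of (i).** We have $\Lambda(\pi+iy)=\overline{\Lambda(iy)}$. By (10), $|\Lambda|=1+O(e^{-L^c})$ on both sides of the strip $0\le\operatorname{Re}z\le\pi$, up to the height $0.99\log L$.

Divide $\Lambda$ by the outer function with boundary modulus $\max(1,|\Lambda|)$. The quotient $\tilde\Lambda$ satisfies $|\tilde\Lambda|\le\min(1,|\Lambda|)$. By Lemma 3(i), $|\tilde\Lambda(\pi/2)|\ge1-CL^{-0.99}$. The Schwarz–Pick lemma gives
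$$1-|\tilde\Lambda(x+iy)|\le CL^{-0.99}e^{|y|}/\sin x .$$
Hence $|\Lambda|\ge1/2$ for $|y|\le0.95\log L$ and $\sin x\ge L^{-0.03}$.

Two thin rectangles remain. On them $1/\Lambda$ is holomorphic and at most $C^L$, by (10), and it is at most 2 on their long sides. Seen from $|y|\le Y$, the short sides have harmonic measure $O(e^{-L^{c}})$. So $1/\Lambda$ is bounded there as well. For $-1/L\le x\le0$, use (10) and $|\Lambda(z+\pi)|\le2$.

**Proof of (iii).** Consider the five rows $(\lambda_1,\lambda_1+\pi,\lambda_2,\lambda_3,\lambda_4)$. For $U\in\mathcal L_5$, let $\bar U\in\mathcal L_4$ be obtained by joining the ends 9 and 10. If $\bar U=0$, then $T_U$ involves only the quotient monodromy of the two lowest rows. By (9) and (i), $|F_L(U)|\le\|U\|e^{-L^c}$.

Let $U_1$ be $X$ with an uncut row added at the bottom. Then $F_L(U_1)=-F_L(\lambda^{(1)})(X)$ and $\bar U_1=\rho X$.

Next add to $X'$ an uncut top row with parameter $\lambda_1+\pi$, and move this row to the second place by (5). This gives $U_2$ with $F_L(U_2)=F_L(\lambda)(X')$. In $\bar U_2$ the last strand of $X'$ is dragged over the top across six other strands. The three crossings on the left are turned by a quarter, which replaces $u$ by $\pi-u$. Thus
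$$\bar U_2=\check R_2(\theta_2-\theta_8)\cdots\check R_7(\theta_7-\theta_8)X'.$$
For $X'=M_1X$ we get $\bar U_1=\bar U_2$. All coefficients are bounded by a power of $L$, and (8) follows. ∎

## 4. The functional relations and their solution

### 4.1. The integral solution

We construct an exact solution of (5), (6) and (8), starting from eight independent angles. Extend them by $\theta_{j+8}=\theta_j+2\pi$, and assume $\operatorname{Re}(\theta_j-\theta_i)>-\pi$ for all $i<j$. This domain is convex. Put
$$\psi_i(b)=\prod_{j=i+1}^{i+8}\frac1{[\theta_j-b]},\qquad K(u)=[u][\pi+u],\qquad\varphi(u)=\frac{\cos(u/2)}{[\pi-u]} .$$
The function $\psi_i$ is always integrated upwards, along a vertical line to the right of $\theta_j-\pi$ for $j\le i$ and to the left of $\theta_j$ for $j>i$. Define
$$\langle\psi_i,\psi_j\rangle=\iint K(b_2-b_1)\,\psi_i(b_1)\psi_j(b_2)\,\frac{db_1\,db_2}{(2\pi i)^2},\qquad \mathcal N=\frac1{3^52^{10}}\prod_{1\le i<j\le8}\varphi(\theta_j-\theta_i).$$

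An exterior of a disc with eight ends has two arcs. Either they are short arcs over the gaps $i$ and $j$, with $2\le j-i\le6$, or they are nested over one gap $i$. Give these exteriors the weights
$$G_{ij}=\mathcal N\langle\psi_i,\psi_j\rangle,\qquad G_{ii}=-\mathcal N\langle\psi_i,\psi_i\rangle .$$
For a filling $X$, let $h(\theta)(X)$ be the total weight of the exteriors whose two sectors of even gaps are joined by $X$. We restrict $h$ to $\mathcal L_4^0$. There a term in which two defects are joined outside the disc contributes zero, so we drop such terms when $e_i$ acts on $G$.

**Lemma 5.** *The functional $h$ satisfies*
$$h(\dots,\theta_{i+1},\theta_i,\dots)=h(\theta)\,\check R_i(\theta_{i+1}-\theta_i),\qquad h(\theta_2,\dots,\theta_9)=-h(\theta)\,\rho .\tag{11}$$
*The functional $F(\lambda)=h(\theta(\lambda))$ satisfies (5), satisfies (6) with $\gamma_L=1$, and obeys $F(\lambda^{(1)})=-F(\lambda)M_1(\lambda)$.*

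*Proof.* Both $K$ and $\varphi$ are invariant under $u\mapsto2\pi-u$. So $\langle\psi_i,\psi_j\rangle=\langle\psi_j,\psi_{i+8}\rangle$, and the weights are well defined and covariant under rotation. A rotation exchanges even and odd gaps. This gives the second relation in (11).

For the first we use the identity
$$[\pi-x][\pi-y]+[\pi-x][y]+[x][y]=[\pi][\pi+y-x].\tag{12}$$
With $x=\theta_{i+1}-b_1$ and $y=\theta_{i+1}-b_2$ it shows that
$$\langle\psi_i,\psi_i\rangle+\langle\psi_i,\psi_{i+1}\rangle+\langle\psi_{i+1},\psi_{i+1}\rangle=0,\tag{13}$$
because on a common contour the total integrand is antisymmetric in $b_1,b_2$.

Put $u=\theta_{i+1}-\theta_i$, with $|\operatorname{Re}u|<\pi$. With $x=\theta_{i+1}-b$ and $y=\theta_i-b$, identity (12) gives
$$\chi_i:=\psi_{i-1}+\psi_i+\psi_{i+1}=[\pi][\pi-u]\prod_{j=i}^{i+9}\frac1{[\theta_j-b]} .\tag{14}$$
Listing the preimages of each exterior under $e_i$, we find
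$$(e_iG)_{ij}=\mathcal N\langle\chi_i,\psi_j\rangle\quad(2\le j-i\le6),\qquad(e_iG)_{ii}=\mathcal N\langle\chi_i,\psi_{i+1}\rangle .\tag{15}$$
For $3\le j-i\le5$ the sum is $G_{i-1,j}+G_{ij}+G_{i+1,j}$. For $j=i+2$ its last term is replaced by $G_{i+1,i+1}+G_{i+2,i+2}$, and (13) applies. The case $j=i+6$ is symmetric. The nested component is $G_{ii}+G_{i-1,i+1}$, and (13) applies again.

Exchanging $\theta_i$ and $\theta_{i+1}$ fixes $\psi_j$ for $j\not\equiv i$. It adds $([u]/[\pi-u])\chi_i$ to $\psi_i$, and it multiplies $\mathcal N$ by $[\pi-u]/[\pi+u]$. By (13) we may write $G_{ii}=\mathcal N\langle\psi_i+\psi_{i+1},\psi_{i+1}\rangle$. Then (15) shows that $G$ becomes $\check R_i(u)G$. This proves (11).

Relation (5) and the relation with $M_1$ are compositions of (11). They hold first where all the intermediate angles lie in our domain, and then by analytic continuation.

It remains to check (6). As $u\to\pi$, the contour of $\chi_i$ is pinched at $b=\theta_i$. Integration against $\chi_i$ becomes evaluation at $\theta_i$, multiplied by
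$$2\sqrt3\prod_{j=i+2}^{i+7}[\theta_j-\theta_i]^{-1}.\tag{16}$$
In (15), the factor $K(b-\theta_i)=[\theta_{i+8}-b][\theta_{i+9}-b]$ removes the two joined ends from $\psi_j(b)$. Also $\varphi(\pi)=3/2$ and $\varphi(x)\varphi(x-\pi)=2[x]$. So joining these ends produces the factor $3\sqrt3\cdot2^6$ and leaves single integrals of the functions $\psi_j$ of the six remaining angles. Joining a second such pair produces $3\sqrt3\cdot2^4$ in the same way.

The two uncut rows of $e_j-1$ are two such pairs. For the four ends that remain, the product of the $\varphi$'s is $9d(\lambda_{j+1}-\lambda_j)$. The constants multiply to $3^52^{10}$. Finally, $e_j$ joins even gaps exactly when $j$ is odd, which gives the sign. ∎

Exactly two fillings contain short arcs at both gaps $i$ and $j$. Let $X_{ij}$ be the one that joins the remaining even gaps, minus the other. By (15),
$$h(X_{ij})=\mathcal N\langle\chi_i,\chi_j\rangle,\qquad2\le j-i\le6.\tag{17}$$
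The elements $X_{ij}$ span $\mathcal L_4^0$. In terms of partitions, they connect $\varnothing$ with the adjacent and opposite pairs, the adjacent pairs with the triples, and "all" with the triples and the double pairs.

### 4.2. Convergence to the integral solution

**The dependence on $\lambda$.** Let $|\operatorname{Re}\lambda_{ij}|<\pi$ for all $i,j$. Put $\Pi(b)=\prod_j\sin(\lambda_j-b)$ and $r_j=\prod_{i\ne j}1/\sin\lambda_{ji}$. Let $\Gamma$ be a vertical line separating the points $\lambda_j-\pi$ from the points $\lambda_j$, and define
$$\mu_m=\int_\Gamma\frac{e^{2imb/3}}{\Pi(b)}\,\frac{db}{2\pi i},\qquad|m|\le2 .$$
Shifting the contour by $\pi$, with an extra factor $b$ when $m=0$, gives
$$\mu_m=\frac{\sum_je^{2im\lambda_j/3}\,r_j}{e^{2\pi im/3}-1}\quad(m\ne0),\qquad\mu:=\mu_0=\frac1\pi\sum_j\lambda_jr_j .\tag{18}$$
For $m\ne0$ the moments belong to the field $\mathbb K$ of rational functions of the $e^{i\lambda_j/3}$. In contrast, $\mu(\lambda^{(j)})=-\mu-r_j$, and a shift of $\lambda_j$ by $6\pi$ adds $6r_j$ to $\mu$. So $\mu$ is transcendental over $\mathbb K$.

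At the angles (4), $\mathcal N$ is a constant times $\prod_{i<j}d(\lambda_{ij})$. For $i=4,8$, integration against $\chi_i$ is the evaluation (16). For the other gaps, $\chi_i$ is a constant times $[\pi-u]/\Pi(b)$ times two brackets, one for each row not adjacent to the gap. Its contour can be taken to be $\Gamma$ or $\Gamma+\pi$. Since $K(u)=\frac14-\frac12\cos\frac{\pi+2u}3$, formula (17) has degree at most two in the $\mu_m$. Hence
$$F=F_0+\mu F_1+\mu^2F_2,$$
where the $F_i$ have entries in $\mathbb K$ and are holomorphic for $|\operatorname{Re}\lambda_{ij}|<\pi$. Put
$$V_1=F_1+2\mu F_2,\qquad V_2=F_2 .$$

Let $M_j$ be $M_1$ conjugated by the exchanges (5) that bring row $j$ to the bottom. It is a product of $\rho$ and of factors $\check R(\pm\lambda_{ji}+n\pi)$, and $F(\lambda^{(j)})=-F(\lambda)M_j$. As $\mu$ is transcendental, this identity remains true with $\mu$ replaced by an indeterminate. Differentiating in that indeterminate gives
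$$V_1(\lambda^{(j)})=V_1(\lambda)M_j,\qquad V_2(\lambda^{(j)})=-V_2(\lambda)M_j.\tag{19}$$
Let $\mathcal M_j$ be the product of the six matrices $M_j$ that shifts $\lambda_j$ by $6\pi$. Then
$$V_2\mathcal M_j=V_2,\qquad V_1\mathcal M_j=V_1+12r_jV_2 .\tag{20}$$

We need one component explicitly. Up to a nonzero constant, $F(X_{17})$ equals
$$\mathcal N\,d(\lambda_{12})\iint_{\Gamma^2}K(\pi+b_2-b_1)\,\frac{[\pi+b_1-\lambda_3][\pi+b_1-\lambda_4][\lambda_3-b_2][\lambda_4-b_2]}{\Pi(b_1)\Pi(b_2)}\,db_1db_2 .$$
The trigonometric polynomial formed by $K$ and the four brackets has the constant term $d(\lambda_{34})/16$. Therefore
$$V_2(X_{17})=\mathrm{const}\cdot d(\lambda_{12})\,d(\lambda_{34})\prod_{i<j}d(\lambda_{ij}),\tag{21}$$
which does not vanish in our domain. Moreover, $V_1(X_{17})/V_2(X_{17})$ is a linear combination of the $\mu_m$ with coefficients independent of $\lambda_1$.

By (20) and (21), $V_1$ and $V_2$ are linearly independent whenever some $\lambda_j$ differs from all the others modulo $\pi$. The coefficients of a functional $D=\delta_1V_1+\delta_2V_2$ can be recovered from
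$$\delta_1=\frac{D\big((\mathcal M_2-1)X_{17}\big)}{12\,r_2\,V_2(X_{17})},\qquad\delta_2=\frac{D(X_{17})-\delta_1V_1(X_{17})}{V_2(X_{17})} .\tag{22}$$

**Reduction to two scalar functions.** Let $S(\lambda)\subset\mathcal L_4^0$ be spanned by the conjugates of $e_1-1$, $e_2-1$, $e_3-1$ that arise from (5) under all permutations of the rows. Relations (5) and (6) determine a functional on $S(\lambda)$, with values in $\mathbb K$. So $V_1$, $V_2$ and
$$D=F_L/\gamma_L-F$$
all vanish on $S(\lambda)$.

**Lemma 6.** *For generic $\lambda$, the subspace $S(\lambda)$ has codimension at most 2 in $\mathcal L_4^0$.*

*Proof.* The rank can only drop in a limit, so we may let $\lambda_j-\lambda_i\to i\infty$ for all $i<j$. Then $\check R_j$ tends to a multiple of the braid generator $g_j=1+\zeta e_j$, where $\zeta=e^{2\pi i/3}$ and $g_j^{-1}=1+\bar\zeta e_j$. Let $S'$ be the span of 1 and the limiting elements.

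The conjugates $g_2e_1g_2^{-1}$ and $g_1e_2g_1^{-1}$ contain $e_1e_2$ and $e_2e_1$ with a coefficient matrix of determinant $\pm(\zeta^2-\bar\zeta^2)\ne0$. So $S'$ contains the subalgebra $\mathcal A=\langle1,e_1,e_2\rangle$, and likewise $\mathcal A'=\langle1,e_2,e_3\rangle$. Their sum has dimension 8.

The same argument in other orders of the rows shows that $S'$ contains $g_3\mathcal Ag_3^{-1}$ and $g_2g_1\mathcal A'(g_2g_1)^{-1}=g_3^{-1}\mathcal Ag_3$. Conjugating $e_1e_2$ and $e_2e_1$, we find in $S'$ the elements
$$\zeta e_1e_3e_2+\bar\zeta e_1e_2e_3+e_1e_3,\qquad\zeta e_3e_2e_1+\bar\zeta e_2e_1e_3+e_1e_3,$$
together with the two obtained by exchanging $\zeta$ and $\bar\zeta$. These four are independent modulo $\mathcal A+\mathcal A'$. So $\dim S'\ge12$, while $\dim\mathcal L_4=14$. ∎

It follows that $D\wedge V_1\wedge V_2$ vanishes identically. Thus $D=\delta_1V_1+\delta_2V_2$, with holomorphic coefficients wherever $D$ is holomorphic and $V_1,V_2$ are independent.

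**Proposition.** *As $L\to\infty$, $\ F_L(\lambda)/\gamma_L\to F(\lambda)$ on $\mathcal L_4^0$ at $\lambda=(0,0,\frac\pi2,\frac\pi2)$.*

*Proof.* Take $\lambda=(z,0,\frac\pi2+\tau,\frac\pi2-\tau)$ with $|\tau|=1/10$. Let $z$ range over the rectangle
$$-1/L\le\operatorname{Re}z\le\pi-1/L,\qquad|\operatorname{Im}z|\le Y .$$
The functionals $V_1,V_2$ are independent throughout: use $\lambda_2$ when $z\ne0$ and $\lambda_3$ when $z=0$. By Lemma 4(i), $\delta_1$ and $\delta_2$ are then holomorphic in the rectangle.

*The vertical sides.* For $z$ on the left side, (19) gives
$$D(z+\pi)+D(z)M_1=\big(\delta_1(z+\pi)+\delta_1(z)\big)V_1(z+\pi)+\big(\delta_2(z+\pi)-\delta_2(z)\big)V_2(z+\pi).$$
The left-hand side is $O(e^{-L^c})$, by (8) and Lemma 3(ii). At distance at least $1/L$ from $\pi\mathbb Z$, formulas (22) lose only a power of $L$. So, up to errors $O(e^{-L^c})$, the function $\delta_1$ takes opposite values on the two vertical sides, and $\delta_2$ takes equal values.

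*The horizontal sides.* Here (18) gives $\mu_m=O(e^{-Y})$. So the integrals of the $\chi_i$ that enter (17) are bounded, and $\|F\|=O(e^{2Y})$. Together with Lemmas 3(ii) and 4(ii), this gives $\|D\|\le CL^2e^{Y/3}$. On these sides we also have
$$\|\mathcal M_2\|\le C,\qquad|r_2|\ge ce^{-Y},\qquad|V_2(X_{17})|\ge ce^{8Y/3},\qquad\Big|\frac{V_1(X_{17})}{V_2(X_{17})}\Big|\le Ce^{-Y}.$$
By (22),
$$|\delta_1|\le CL^2e^{-4Y/3},\qquad|\delta_2|\le CL^2e^{-7Y/3}.$$

Integrate $\delta_1(z)/\sin z$ and $\delta_2(z)\cot z$ around the rectangle. The only pole is $z=0$, and the vertical sides cancel up to $O(e^{-L^c})$. We obtain
$$|\delta_1(0)|+|\delta_2(0)|\le CL^2e^{-7Y/3}=CL^{-1/10}.$$
So $D\to0$ at $z=0$, uniformly on the circle $|\tau|=1/10$. The maximum principle gives the same at $\tau=0$. ∎

### 4.3. Calculation of the amplitudes

Let
$$\theta^*=(0,0,\tfrac\pi2,\tfrac\pi2,\pi,\pi,\tfrac{3\pi}2,\tfrac{3\pi}2),\qquad h^*=h(\theta^*).$$
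These are the directions of the eight ends of $B_1$, whose corners are the even gaps. By (11), $F(0,0,\frac\pi2,\frac\pi2)=h^*\mathcal B$. So (7) and the Proposition give $H_L/\gamma_L\to h^*$.

Divide the formula of Lemma 3(iii) by $\gamma_L$. Its error term tends to zero by Lemma 3(ii). Letting $L\to\infty$ and then $R\to\infty$, Lemma 1 gives
$$h^*=h^*(\mathrm{all}-\varnothing)\,\Phi^*.$$
Also $h^*(X_e)=\pm1$, by Lemma 3(ii). So $\Phi^*(X_e)\neq0$, the limit $\Phi$ of Theorem 2 exists, and $\Phi=\pm h^*$. The sign is plus, because $\Phi(X_{24})\ge0$ and we are about to find $h^*(X_{24})>0$.

**Proof of (1).** We have $A_{\rm adj}=h^*(X_{24})$ and $A_{\rm opp}=h^*(X_{26})$. The values $\varphi(0)=2/\sqrt3$, $\varphi(\pi/2)=\varphi(3\pi/2)=\sqrt2$ and $\varphi(\pi)=3/2$ give $\mathcal N=3/64$.

In (14) for $i=2$, put $b=-\pi/4+3it/2$, $\xi=\cosh t$ and $\sigma=\sqrt3/2$. Pairing the ten factors, we get
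$$\chi_2(b)\,\frac{db}{2\pi i}=\frac{6\sqrt3}{\pi}\,\frac{dt}{(\xi-\sigma)\,\xi^2\,(\xi+\sigma)^2}.$$
The functions $\chi_4$ and $\chi_6$ are the translates of $\chi_2$ by $\pi/2$ and $\pi$. The measure is even in $t$. So $K$ may be replaced by $\frac14(1+\xi_1\xi_2)$ in $\langle\chi_2,\chi_4\rangle$, and by $\frac14(1+2\xi_1\xi_2)$ in $\langle\chi_2,\chi_6\rangle$. Hence
$$A_{\rm adj}=\frac{81}{64\pi^2}\left(I_0^2+I_1^2\right),\qquad A_{\rm opp}=\frac{81}{64\pi^2}\left(I_0^2+2I_1^2\right),\qquad I_m=\int_{\mathbb R}\frac{\xi^m\,dt}{(\xi-\sigma)\xi^2(\xi+\sigma)^2}.$$

The integrals over $\mathbb R$ of
$$\frac1{\xi-\sigma},\quad\frac1{\xi+\sigma},\quad\frac1{(\xi+\sigma)^2},\quad\frac1\xi,\quad\frac1{\xi^2}$$
are $\frac{10\pi}3$, $\frac{2\pi}3$, $8-\frac{4\pi}{\sqrt3}$, $\pi$ and $2$, respectively. Partial fractions give
$$I_0=\frac{16}9\left(2\pi-3\sqrt3\right),\qquad I_1=\frac{16}9\Big(3-\frac{\pi}{\sqrt3}\Big).$$
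Substitution yields (1).

**Proof of (2).** The tiles of the bonds $vv_1$ and $vv_2$ form a domino. Its five fillings are the partitions of $\{v_1,v,v_2\}$. Keep the other two bonds at $v$ random.

The half-turn about the centre of the domino exchanges sites with dual sites. It exchanges the two extreme partitions and fixes each of the three intermediate ones. The uniform limit in Lemma 1 is unaffected by moving the centre of $B_R$ by one step. So the value of each intermediate partition lies halfway between the values of the two extremes. Each half equals the pivotal amplitude of the bond $vv_1$, which is 1.

Writing this out for the partitions that join $\{v_1,v\}$, $\{v_1,v_2\}$ and $\{v_1,v,v_2\}$ gives
$$\frac{A_{\rm opp}+A_{\rm tri}}4=1,\qquad\frac{2A_{\rm adj}+A_{\rm two}}4=1,\qquad\frac{2A_{\rm tri}+A_{\rm all}}4=2 .$$
These equations are equivalent to (2). Theorem 2 is proved, and with it Theorem 1. ∎

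## 5. Conclusion

We have found all the pivotal amplitudes of a site and its four neighbours in critical bond percolation on $\mathbb Z^2$. They give the exact tangent to the site-bond critical curve, and show that this curve is not algebraic over $\overline{\mathbb Q}$. Duality alone fixes the amplitudes of a defect with three terminals. A site has four, and the number $\pi$ enters through the moment $\mu_0$, which is linear in the spectral parameters.

Several questions remain open. The arithmetic nature of the site threshold itself is not decided by the tangent at the opposite end of the curve. The curvature at $s=1$ involves sums over pairs of distant defects, which our observable does not describe. It would also be of interest to extend the calculation to larger defects and to isoradial graphs, where more moments of the same kind should appear.
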